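\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sign}

\title{Nonlinear stability of planar Cahn--Hilliard fronts under nonlocalized deformations of small slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a blow-up argument on three separate space-time scales, we show that the planar front of the Cahn--Hilliard equation is nonlinearly stable, in every dimension at least two, under arbitrary deformations of small Lipschitz constant. The displacement may be unbounded, and no decay or periodicity along the front is assumed. For bounded displacements we obtain Lyapunov stability in $L^\infty$. We also prove that the interface is asymptotic for large time, uniformly in space, to the Mullins--Sekerka evolution of its initial graph. In particular, shallow wedges and cones converge to self-similar profiles on the scale $t^{1/3}$.
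\end{abstract}

\section{Introduction}

This paper concerns the stability, under perturbations that do not decay along the interface, of the planar front $Q(z)=\tanh(z/\sqrt2)$ of the Cahn--Hilliard equation
\begin{equation}\label{CH}
u_t=\Delta\mu,\qquad \mu=-\Delta u+u^3-u,
\end{equation}
where $X=(x,z)\in\R^d\times\R$, $d\ge1$ and $t>0$.

On the line, stability of the front is known by several methods \cite{BKT,CCO,OSW1,KS}. For $d\ge2$, Korvola, Kupiainen and Taskinen \cite{KKT} proved stability under perturbations decaying like $|X|^{-r}$, $r>d+2$, and showed that the disturbance spreads along the front on the scale $t^{1/3}$. Howard \cite{H} treated all $d\ge1$, for perturbations integrable in $x$ and algebraically decaying in $z$. See \cite{DGS} for strips and \cite{COW,OSW2} for the sharp-interface model. The results on the whole space rely on localization in $x$. They exclude a periodically corrugated front, and even more so a front with a corner.

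For reaction--diffusion fronts, localization has been removed: by comparison principles in the scalar case \cite{MNT,RR}, and recently for systems by de Rijk and van Winden \cite{RW}, who allow all small bounded perturbations. Equation \eqref{CH} has no comparison principle. It also lacks the one-dimensional spectral gap assumed in \cite{RW}, because the interface exchanges mass with a bulk that relaxes only diffusively.

On large scales this exchange should be described by the Mullins--Sekerka flow \cite{P}. That limit was justified on bounded domains, for smooth interfaces on finite time intervals in \cite{ABC} and in a varifold sense in \cite{C}. Two problems thus remain, to our knowledge, open: (i) to prove stability of the front without localization along it, and (ii) to show that the Mullins--Sekerka flow governs the resulting noncompact interface as $t\to\infty$.

We solve both for every initial interface of small slope; see Theorems \ref{main} and \ref{asym}. This class is invariant under the Mullins--Sekerka scaling, so the nonlinearity does not become negligible for large time. The proof uses no Green function bounds. It reduces the a priori estimate to Liouville theorems for the linearized Cahn--Hilliard equation, the linearized Mullins--Sekerka flow, and the heat equation in a half-space.

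Tracking a wave by a shift that depends on space and time is a standard device \cite{G,K,JZ}. The blow-up method for H\"older seminorms is Simon's \cite{S}. For the Allen--Cahn equation, estimates of level sets uniform in the layer width are proved in \cite{WW,NW}. Small Lipschitz data and self-similar limits for local geometric flows are treated in \cite{KL,DY}, and self-similar Hele-Shaw flows out of corners are constructed in \cite{AP}.

\section{The Planar Front and Assumptions on the Data}

We write $\|\cdot\|$ for the supremum norm and $[\cdot]_\alpha$ for the H\"older seminorm, both in the space variables, and $\jb y=(1+|y|^2)^{1/2}$. We set
\[
\gamma=\frac{\sqrt2}3,\qquad \kappa[h]=\dv\frac{\nabla h}{\sqrt{1+|\nabla h|^2}}.
\]
The front satisfies $\sqrt2Q'=1-Q^2$ and $Q''=Q^3-Q$. Let $V=3Q^2-1$, $L=-\Delta+V(z)$, $A=\partial_z+\sqrt2Q$ and $A^*=-\partial_z+\sqrt2Q$. The classical Darboux factorization reads
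\begin{equation}\label{fact}
L=-\Delta_x+A^*A,\qquad AL=(-\Delta+1+Q^2)A,\qquad AQ'=0.
\end{equation}
In particular $L\ge0$ on $L^2$.

Fix exponents
\begin{equation}\label{exps}
0\le\theta\le1,\qquad \frac{1+2\theta}3<\beta<\frac{2+2\theta}3 .
\end{equation}
We consider measurable data $u_0=Q(z-h_0(x))+v_0(x,z)$ such that, for a small $\eps>0$:
\begin{enumerate}
\item[(H1)] $|h_0(x)-h_0(x')|\le\eps\min\{|x-x'|,\,|x-x'|^{1-\theta}\}$ for all $x,x'$.
\item[(H2)] $|v_0(x,z)|\le\eps\jb{z-h_0(x)}^{-\beta}$.
\end{enumerate}
For $\theta=0$, (H1) says only that the slope is small. For $\theta=1$ the oscillation is small as well. The upper bound on $\beta$ excludes no data, since (H2) becomes weaker when $\beta$ is decreased. Throughout,
\begin{equation}\label{sigma}
\alpha:=2+2\theta-3\beta\in(0,1),\qquad
\sigma(t):=t^{-(1+\theta+\alpha)/3}=t^{-(\alpha+\beta)/2}.
\end{equation}
Note that $\sigma$ is integrable at $0$ and that $\theta<\beta<2$.

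\begin{remark}
The lower bound on $\beta$ has a heuristic explanation. By time $t$ the front can absorb the excess mass within distance $\sqrt t$, which for $\beta<1$ moves it by about $t^{(1-\beta)/2}$. The bound says that this is less than the displacement $t^{(1-\theta)/3}$ that (H1) allows on the scale $t^{1/3}$. We make no claim of optimality.
\end{remark}

Solutions are understood in the mild sense, with respect to $e^{-t\Delta^2}$. For bounded data they are unique, smooth for $t>0$, and can be continued while they remain bounded. A bound on $u$ gives bounds on all its derivatives away from $t=0$.

\begin{lemma}\label{short}
Let $T\ge2$, let $\bar h_0$ be a mollification of $h_0$ on the unit scale, and let $\eps\le\eps(T)$. Then the solution exists on $[0,T]$, and $v=u-Q(z-\bar h_0)$ satisfies
\[
|v|\le C_T\,\eps\jb{z-h_0}^{-\beta}.
\]
For $\frac12\le t\le T$, bounds of the same form hold for $\mu$ and for each derivative of $v$ and $\mu$. For these times $\{u=0\}$ is a graph $z=h(x,t)$, and $h-h_0$ and each derivative of $h$ are $O_T(\eps)$.
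\end{lemma}

\begin{proof}
The difference $h_0-\bar h_0$ and all derivatives of $\bar h_0$ are $O(\eps)$. With $Q$ evaluated at $z-\bar h_0$,
\[
v_t+\Delta^2v=\Delta\big(Q'\Delta\bar h_0-Q''|\nabla\bar h_0|^2+(3Q^2-1)v+3Qv^2+v^3\big).
\]
For $t\le T$, the operator $\nabla^je^{-t\Delta^2}$ has norm at most $C_Tt^{-j/4}$ on $L^\infty$ with weight $\jb{z-h_0}^\beta$. Duhamel's formula and the usual bootstrap give the bounds on $v$, and hence on $\mu$. The implicit function theorem gives the rest.
\end{proof}

\section{Linear Estimates}

We need one elliptic estimate and two Liouville theorems. The first result expresses that a Dirichlet condition on the interface removes the translation mode. For $\eta>0$ put $f^*(X)=\sup_Ye^{-\eta|X-Y|}|f(Y)|$.

\begin{lemma}\label{max}
There are $c_0,\eta>0$ with the following property. Let $w\in C^2(\R^{d+1})$ have polynomial growth and solve $-\Delta w+cw=f$.
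\begin{enumerate}
\item[(i)] If $c\ge1$, then $|w|\lesssim f^*$.
\item[(ii)] If $\Gamma$ is the graph of $h$, $\|\nabla h\|+\|\nabla^2h\|\le c_0$ and $\|c-V(z-h)\|\le c_0$, then $|w|\lesssim f^*+(1_\Gamma w)^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $y\ge0$ the function
\[
\psi(y)=Q'(y)\Big(1+\int_0^y\frac{1-Q}{(Q')^2}\Big)
\]
solves $-\psi''+V\psi=1$. It is positive, tends to $\frac12$, and has bounded derivatives. Fix $X$, and for $Y=(x,z)$ let $\Psi(Y)=\psi(|z-h(x)|)e^{\eta\jb{Y-X}}$. In case (ii), if $c_0$ and $\eta$ are small, then $(-\Delta+c)\Psi\ge\frac12e^{\eta\jb{Y-X}}$ off $\Gamma$. The ratio $|w|/\Psi$ tends to zero at infinity, so it attains its maximum at some $Y$. Either $Y\in\Gamma$, or the equation bounds the maximum by $2e^{-\eta\jb{Y-X}}|f(Y)|$. This proves (ii). For (i), replace $\psi$ by $1$.
\end{proof}

The next proof shows first that the solution is a polynomial in time, as is done for the heat equation in \cite{LZ}.

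\begin{proposition}\label{liouCH}
Let $U=V(z)$ or $U=2$. Let $m$ be a smooth solution of $m_\tau=(-\Delta+U)\Delta m$ for $\tau\le0$, with $\nabla m$ and all its derivatives bounded. If
\[
|m(X,\tau)-m(X',\tau')|\lesssim(|X-X'|+|\tau-\tau'|^{1/2})^\alpha,
\]
then $m$ is constant.
\end{proposition}

\begin{proof}
The field $J=\nabla m$ solves $J_\tau=-BJ$, where $BF=\Delta^2F-\nabla(U\dv F)$. The operator $B$ is self-adjoint on $L^2$ vector fields, with domain $H^4$. It is nonnegative, because $\|\Delta F\|_{L^2}\ge\|\nabla\dv F\|_{L^2}$ and $-\Delta+U\ge0$.

For large $T$ let $\omega=e^{-\jb X/T}$ and $B_T=\omega B\omega^{-1}$. Then $B_T-B$ has order three, and its coefficients and their derivatives are $O(1/T)$. Hence
\[
|((B_T-B)F,F)|\lesssim T^{-1}\|F\|_{H^2}^2\lesssim T^{-1}\big((BF,F)+\|F\|_{L^2}^2\big).
\]
For a suitable fixed $C$, the elliptic operator $B_T+C/T$ therefore has numerical range in $\{|\arg\lambda|\le\pi/4\}$. The standard bounds for $m$-sectorial operators give $\|B_T^je^{-TB_T}\|_{L^2\to L^2}\le C_jT^{-j}$. Since $(\omega J)_\tau=-B_T(\omega J)$,
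\[
\|\omega\,\partial_\tau^jJ(\tau)\|_{L^2}\le C_jT^{-j}\|\omega J(\tau-T)\|_{L^2}\lesssim T^{(d+1)/2-j}.
\]
Letting $T\to\infty$ with $j$ large, we see that $J$ is a polynomial in $\tau$. Being bounded, it is independent of $\tau$.

Thus $m_\tau$ is independent of $X$, and by the equation also of $\tau$. The H\"older bound forces $m_\tau=0$, so $(-\Delta+U)\Delta m=0$. If $U=2$, then $\Delta m=0$ by Lemma \ref{max}(i). If $U=V$, that lemma and \eqref{fact} give $A\Delta m=0$. Then $\Delta m=a(x)Q'(z)$ with $a$ bounded and harmonic, hence constant. Testing with a cutoff at scale $R$ gives $|a|R^d\lesssim R^{d-1+\alpha}$, so $a=0$. In both cases $m$ is harmonic and sublinear, and so constant.
\end{proof}

\begin{proposition}\label{liouMS}
Let $H$ and its first two $x$-derivatives be continuous on $\R^d\times I$. Let $m$ be locally bounded on $\R^{d+1}\times I$, with $[m(\tau)]_\alpha$ locally essentially bounded in $\tau$. Suppose that
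\begin{equation}\label{linMS}
\Delta m=-2H_\tau\,\delta_0(z),\qquad m(x,0,\tau)=\gamma\big(\Delta H(x,\tau)-\Delta H(0,\tau)\big),
\end{equation}
in distributions and for almost every $\tau$, respectively. Then $H=0$ in each of the following cases:
\begin{enumerate}
\item[(I)] $I=(-\infty,0]$ and $|H|\lesssim(|x|+|\tau|^{1/3})^{2+\alpha}$;
\item[(II)] $I=(0,1]$, $H$ is bounded, and $H(\tau)\to0$ in distributions as $\tau\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For almost every $\tau$, the function $m(\tau)$ is harmonic and sublinear in each half-space, so it is the Poisson extension of its trace. Hence $\Delta m=-2\big(|\nabla_x|m(\cdot,0,\tau)\big)\delta_0(z)$, and $H_\tau=\gamma|\nabla|\Delta H$. If $\hat\phi\in C_c^\infty(\R^d\setminus\{0\})$, it follows that
\[
\int H(\tau)\phi=\int H(\tau')\,e^{-\gamma(\tau-\tau')|\nabla|^3}\phi,\qquad\tau'<\tau .
\]
In case (I) let $\tau'\to-\infty$; the test function on the right decays exponentially in every Schwartz seminorm. In case (II) let $\tau'\to0$. Either way the left side vanishes, so $H(\tau)$ is a polynomial, of degree at most two by the growth bound. Then $\Delta H$ is constant in $x$, and $H_\tau=0$. Finally $H=0$, by the bound near $x=0$ in case (I) and by the initial condition in case (II).
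\end{proof}

\section{Nonlinear Stability}

We can now state and prove the stability theorem.

\begin{theorem}\label{main}
Let $d\ge1$ and let $\theta,\beta$ satisfy \eqref{exps}. There are $\eps_0,C>0$ such that, under (H1)--(H2) with $\eps\le\eps_0$, the solution of \eqref{CH} exists for all time. For $t\ge1$ its zero set is the graph of a smooth function $h(\cdot,t)$, and
\begin{align}
\|h(t)-h_0\|+t^{1/3}\|\nabla h(t)\|+t^{2/3}\|\nabla^2h(t)\|&\le C\eps\,t^{(1-\theta)/3},\label{main1}\\
\Big\|u(t)-Q\Big(\frac{z-h}{\sqrt{1+|\nabla h|^2}}\Big)\Big\|+\|\mu(t)\|&\le C\eps\,t^{-\beta/2}.\label{main2}
\end{align}
In particular, if $|u_0-Q(z)|\le\eps\jb z^{-\beta}$ with $\beta>1$ and $\eps$ small, then $\|u(t)-Q\|\le C\eps$ for all $t\ge0$.
\end{theorem}

\begin{remark}
With $\theta=0$ the theorem covers wedges and cones, such as $h_0=\eps|x_1|$ and $h_0=\eps|x|$. These data are at $L^\infty$ distance $2$ from every planar front. They therefore lie outside the classes of \cite{KKT,H}, and also outside the analogue of the class of \cite{RW}.
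\end{remark}

\subsection{Nonlinear Layer Estimates}

We first work at a fixed time and derive the Gibbs--Thomson relation with a pointwise error. For a graph $\Gamma=\{z=h(x)\}$ write $\mu_\Gamma(x)=\mu(x,h(x))$.

\begin{lemma}\label{layer}
There is $c_1>0$ with the following property. Let $u$ and $h$ be smooth, with $u=0$ on $\Gamma$, and put $\mu=-\Delta u+u^3-u$, $b=\|\nabla\mu\|_{C^2}$ and $a=\|\nabla^2h\|+b$. If each of $\|u-Q(z-h)\|$, $\|\nabla h\|$, $\|\mu\|$ and $a$ is at most $c_1$, then
\begin{align}
\big\|u-Q\big((z-h)/\jb{\nabla h}\big)\big\|&\lesssim\|\mu\|+a,\label{lay1}\\
\|u-Q(z-h)\|_{C^2}&\lesssim\|\mu\|+a+\|\nabla h\|^2,\label{lay2}\\
\|\mu_\Gamma-\gamma\kappa[h]\|_{C^1}&\lesssim a^2+b.\label{lay3}
\end{align}
\end{lemma}

\begin{proof}
By interior estimates, $u$ is bounded in $C^4$. Translate an arbitrary point of $\Gamma$ to the origin, and set
\[
p=\nabla h(0),\quad s=\frac{z-p\cdot x}{\jb p},\quad w=u-Q(s),\quad\mu_0=\mu(0),\quad a_0=a+|\mu_0|.
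\]
Then $-\Delta w+cw=\mu$ with $c=u^2+uQ(s)+Q(s)^2-1$. We have $s=(z-h)/\jb p+O(a|x|^2)$. Hence $w=O(a|x|^2)$ on $\Gamma$, and $c=\tilde c+O(a|x|^2)$ with $\|\tilde c-V(z-h)\|\lesssim c_1$. Since $w$ is bounded, we may move $(c-\tilde c)w$ to the right side. Lemma \ref{max}(ii) gives
\[
|w|\lesssim a\jb x^2+\mu^*,\qquad\text{where }\mu^*\lesssim\min\{\|\mu\|,\,a_0\jb X\}.
\]
By interior estimates, $w$ and its first two derivatives are $O(\|\mu\|+a)$ on the line $x=0$. On that line, $Q(s)-Q(z-h)$ and its first two derivatives are $O(|p|^2+a)$. This proves \eqref{lay1} and \eqref{lay2}. In the same way, $|\nabla^jw|\lesssim a_0\jb X^2$ for $j\le3$.

Complete $s$ to orthonormal coordinates $(x',s)$, and let $L$, $A$ and $Q$ now refer to the variable $s$. Then
\[
Lw=\mu_0+R,\qquad R=\mu-\mu_0-3Qw^2-w^3,\qquad|\nabla^jR|\lesssim(a_0^2+b)\jb X^4\quad(j\le2).
\]
Since $(-\partial_s^2+1+Q^2)Q=2Q$, \eqref{fact} shows that $f=Aw-\mu_0Q/\sqrt2$ solves $(-\Delta+1+Q^2)f=AR$. Lemma \ref{max}(i) and interior estimates give $f=O(a_0^2+b)$ in $C^2$ near the origin. Also $A^*Q/\sqrt2-1=-Q'/\gamma$. Therefore
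\begin{equation}\label{tang}
\Delta_{x'}w=A^*Aw-\mu_0-R=-\gamma^{-1}\mu_0Q'(s)+O(a_0^2+b)
\end{equation}
in $C^1$ near the origin.

Write $\Gamma$ as $s=g(x')$, so that $g(0)=0$ and $\nabla g(0)=0$. Differentiating $Q(g)+w(x',g)=0$, we find at the origin
\[
(Q'(0)+w_s)g_{ij}=-w_{ij},\qquad
(Q'(0)+w_s)g_{ijl}=-w_{ijl}-w_{is}g_{jl}-w_{js}g_{il}-w_{ls}g_{ij}.
\]
At that point the mean curvature is $\Delta g$ and its tangential gradient is $\nabla\Delta g$. So \eqref{tang} yields
\[
|\gamma\kappa-\mu_0|+|\nabla\kappa|\lesssim a_0^2+b .
\]
Since $|\kappa|\lesssim a$ and $a_0$ is small, this forces $a_0\lesssim a$. As $|\nabla\mu_\Gamma|\lesssim b$, \eqref{lay3} follows.
\end{proof}

\subsection{Norms for the Interface and the Bulk}

Let $T\ge2$. Call a solution on $[0,T]$ \emph{graphical} if, for $1\le t\le T$, its zero set is the graph of a smooth function $h(\cdot,t)$ and $\|u-Q(z-h)\|\le c_1$. Let $M_h$ and $M_\mu$ be the least constants such that, whenever $\max\{1,t/2\}\le t'\le t\le T$,
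\begin{equation}\label{Mh}
\begin{gathered}
\|h(t)-h_0\|\le M_h\,t^{(1-\theta)/3},\qquad[\nabla^2h(t)]_\alpha\le M_h\,\sigma(t),\\
\|h(t)-h(t')\|\le M_h\,\sigma(t)|t-t'|^{(2+\alpha)/3},
\end{gathered}
\end{equation}
and
\begin{equation}\label{Mmu}
\begin{gathered}
\|\mu(t)\|\le M_\mu\,t^{-\beta/2},\\
|\mu(X,t)-\mu(X',t')|\le M_\mu\,\sigma(t)\big(|X-X'|+|t-t'|^{1/2}\big)^\alpha.
\end{gathered}
\end{equation}
Thus a length $r$ corresponds to a time $r^3$ for the interface and to a time $r^2$ in the bulk. Put $M=\eps+M_h+M_\mu$, and suppose for the rest of this subsection that $M$ is small.

Interpolate on balls of radius $t^{1/3}$, using (H1), and on balls of radius $|t-t'|^{1/3}$. This gives, for $j=1,2$,
\begin{equation}\label{interp}
\begin{aligned}
\|\nabla^jh(t)\|&\lesssim(\eps+M_h)\,t^{(1-\theta-j)/3},\\
\|\nabla^j(h(t)-h(t'))\|&\lesssim M_h\,\sigma(t)|t-t'|^{(2+\alpha-j)/3}.
\end{aligned}
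\end{equation}
From \eqref{Mh} and \eqref{interp} we get, for all $t,t'\in[1,T]$,
\begin{equation}\label{flat}
|h(x,t)-h(x',t')|\lesssim M\big(|x-x'|+|t-t'|^{1/3}\big).
\end{equation}
The difference $\kappa[h]-\Delta h$ is linear in $\nabla^2h$, with smooth coefficients of size $O(|\nabla h|^2)$. Hence
\begin{equation}\label{curv}
[\kappa[h]-\Delta h]_\alpha\lesssim M^3\sigma(t).
\end{equation}

The chemical potential satisfies
\begin{equation}\label{mueq}
\mu_t=(-\Delta+3u^2-1)\Delta\mu .
\end{equation}
Constants solve this linear equation, and its coefficient is bounded with all derivatives for $t\ge1$. Apply interior estimates to $\mu$ minus a constant on unit cylinders, and use Lemma \ref{short} for $t\le2$. We obtain
\begin{equation}\label{dmu}
\|\nabla\mu(t)\|_{C^j}+\|\mu_t(t)\|_{C^j}\le C_jM\sigma(t),\qquad j\ge0.
\end{equation}
So Lemma \ref{layer} applies, with $a\lesssim Mt^{-(1+\theta)/3}$. With $e:=\mu_\Gamma-\gamma\kappa[h]$, it gives
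\begin{equation}\label{slave}
\|u-Q(z-h)\|_{C^2}\lesssim Mt^{-\beta/2}+M^2t^{-2\theta/3},\qquad
\|e\|_{C^1}\lesssim M^2\sigma(t)+\|\nabla\mu\|_{C^2}.
\end{equation}
In particular $\|\nabla_xu_z\|\lesssim M$, and $u_z\ge\frac12$ on $\Gamma$. Since $h_t=-u_t/u_z$ there, $\|h_t\|\le2\|\Delta\mu\|$.

\subsection{Nonlinear Blow-up Argument}

\begin{proposition}\label{apriori}
There are $M_0,C_0>0$, independent of $T$, such that every graphical solution with $M\le M_0$ satisfies $M\le C_0\eps$.
\end{proposition}

If this is false, there is a sequence of graphical solutions with $M\to0$ and $\eps/M\to0$. We fix such a sequence, mostly suppress its index $k$, and pass to subsequences freely. The symbol $o(\cdot)$ refers to $k\to\infty$. The next three lemmas show that $M_h+M_\mu=o(M)$. This contradicts the definition of $M$ and so proves the proposition.

By Lemma \ref{short}, on any fixed time interval all the quantities to be estimated are $O(\eps)=o(M)$. Hence the times $t_*$ selected below tend to infinity.

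\begin{lemma}[Unit scale]\label{unit}
Uniformly for $1\le t\le T$,
\[
\|\nabla\mu\|_{C^2}+\|\mu_t\|+\|h_t\|+\|e\|_{C^1}=o(M\sigma(t)).
\]
\end{lemma}

\begin{proof}
Take any points $(X_*,t_*)$ with $t_*\to\infty$, and set
\[
m_k(X,\tau)=\frac{\mu(X_*+X,t_*+\tau)-\mu(X_*,t_*)}{M\sigma(t_*)},\qquad-t_*/2\le\tau\le0.
\]
By \eqref{mueq} and \eqref{dmu}, $m_k$ converges locally with all derivatives. By \eqref{flat} and \eqref{slave}, $u(X_*+X,t_*+\tau)$ converges locally uniformly to $\pm1$ or to a fixed translate of $Q(z)$. After a translation in $z$, the limit of $m_k$ therefore satisfies the hypotheses of Proposition \ref{liouCH}, and is constant. This bounds the first two terms. The other two are controlled by these, by \eqref{slave} and the line following it.
\end{proof}

Combining the lemma with \eqref{curv}, we obtain
\begin{equation}\label{GT}
[\mu_\Gamma-\gamma\Delta h]_\alpha=o(M\sigma(t)).
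\end{equation}

\begin{lemma}[Interface scale]\label{interface}
$M_h=o(M)$.
\end{lemma}

\begin{proof}
\emph{Step 1: rescaling.} Suppose not. Then there are a constant $c>0$, points $(x_*,t_*)$ and radii $r>0$ such that, with $\ell=t_*^{1/3}$ and $N=M\sigma(t_*)r^\alpha$, one of the following holds:
\begin{align*}
&|h(x_*,t_*)-h_0(x_*)|\ge cNr^2,&&r=\ell;\\
&|\nabla^2h(x_*+r\xi,t_*)-\nabla^2h(x_*,t_*)|\ge cN,&&|\xi|=1;\\
&|h(x_*,t_*)-h(x_*,t_*-r^3)|\ge cNr^2,&&r^3\le t_*/2.
\end{align*}
In each alternative $r\lesssim\ell$; in the second this follows from \eqref{interp}. Hence $Nr\lesssim M\to0$. We distinguish two cases.
\begin{enumerate}
\item[(I)] If $r/\ell\to0$, put $I=(-\infty,0]$ and $t=t_*+r^3\tau$. Let $P$ be the second-order Taylor polynomial of $h(\cdot,t_*)$ at $x_*$.
\item[(II)] If $r/\ell$ has a positive limit, replace $r$ by $\ell$, so that $N=Mr^{-1-\theta}$. Put $I=(0,1]$, $t=r^3\tau$ and $P=h_0(x_*)$.
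\end{enumerate}
By (H1), \eqref{Mh} and \eqref{interp}, the functions
\[
H_k(x,\tau)=\frac{h(x_*+rx,t)-P(x_*+rx)}{Nr^2}
\]
converge locally uniformly on $\R^d\times I$, together with two $x$-derivatives, to a function $H$. The selected inequality gives $H\not\equiv0$. In case (I), $|H|\lesssim(|x|+|\tau|^{1/3})^{2+\alpha}$. In case (II), $|H|\le\tau^{(1-\theta)/3}$, because $\eps/M\to0$. We shall reach a contradiction by verifying the remaining hypotheses of Proposition \ref{liouMS}. Constants below may depend on the fixed times $\tau,\tau'$ and test functions.

\emph{Step 2: bounded $r$.} Here we are in case (I). Lemma \ref{unit} gives $\partial_\tau H_k=o(r^{1-\alpha})$ and $\mu_\Gamma(x_*+rx,t_*)-\mu_\Gamma(x_*,t_*)=o(N)$ for bounded $x$. By \eqref{GT}, $H_\tau=0$ and $\Delta H=0$. So \eqref{linMS} holds with $m=0$. From now on we assume $r\to\infty$.

\emph{Step 3: the boundary condition.} Let $X_*=(x_*,h(x_*,t_*))$ and
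\[
m_k(X,\tau)=\frac{\mu(X_*+rX,t)-\mu(X_*,t)}N .
\]
Then $[m_k(\tau)]_\alpha\le\sigma(t)/\sigma(t_*)$. So $m_k$ converges weak-$*$ in $L^\infty_{\rm loc}$ to some $m$, with $[m(\tau)]_\alpha$ locally bounded. By \eqref{flat}, the rescaled interface converges locally uniformly to $\{z=0\}$. Hence \eqref{GT} gives, locally uniformly,
\[
\big|m_k(x,z,\tau)-\gamma\big(\Delta H(x,\tau)-\Delta H(0,\tau)\big)\big|\le C|z|^\alpha+o(1).
\]
This inequality passes to the weak limit and gives the second equation in \eqref{linMS}.

\emph{Step 4: conservation of mass.} Fix $\phi\in C_c^\infty(\R^{d+1})$ and put $\phi_r(X)=\phi((X-X_*)/r)$. Suppose that $U=U_k$ is uniformly bounded, that $U(X_*+rX)\to\sgn z$ almost everywhere, and that $\zeta(x_*+rx)/(Nr^2)\to Z(x)$ locally uniformly. Then
\begin{equation}\label{shear}
\frac1{Nr^{d+2}}\int\big(U(x,z-\zeta(x))-U(x,z)\big)\phi_r\,dX\longrightarrow-2\int Z(x)\phi(x,0)\,dx.
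\end{equation}
Indeed, move the shift onto $\phi_r$ and expand to first order, which is justified by $Nr\to0$. Then use $\int\sgn(z)\,\phi_z\,dz=-2\phi(x,0)$.

Fix $\tau'<\tau$ in $I$, with $\tau'\ge\tau/2$ in case (II), and let $t'<t$ be the corresponding times. Put $\zeta=h(t)-h(t')$ and $\tilde u(x,z)=u(x,z-\zeta(x),t')$. By \eqref{Mh} and \eqref{interp}, $\|\nabla^j\zeta\|\lesssim Nr^{2-j}$ for $j\le2$. The difference $w=u(t)-\tilde u$ vanishes on the interface at time $t$, and it solves
\[
-\Delta w+(u^2+u\tilde u+\tilde u^2-1)w
=\mu(X,t)-\big(\mu+u_z\Delta\zeta+2\nabla\zeta\cdot\nabla_xu_z-|\nabla\zeta|^2u_{zz}\big),
\]
where $\mu$ and $u$ in the last bracket are evaluated at $(x,z-\zeta,t')$. By \eqref{Mmu}, the two values of $\mu$ differ by $O(M\sigma(t_*)r^{3\alpha/2})=O(Nr^{\alpha/2})$. The other three terms are $O(N)$, $O(MNr)$ and $O(N^2r^2)$. All four are $o(Nr)$.

Lemma \ref{max}(ii) now gives $\|w\|=o(Nr)$, so $\int w\phi_r=o(Nr^{d+2})$. On the other hand, \eqref{CH} gives
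\[
\int(u(t)-u(t'))\phi_r\,dX=Nr^{d+2}\int_{\tau'}^\tau\!\!\int m_k\Delta\phi .
\]
Applying \eqref{shear} with $U=u(t')$, we conclude that
\[
-2\int\big(H(x,\tau)-H(x,\tau')\big)\phi(x,0)\,dx=\int_{\tau'}^\tau\!\!\int m\Delta\phi .
\]
This is the first equation in \eqref{linMS}.

\emph{Step 5: the initial condition in case (II).} Now $Nr^{d+2}=Mr^{d+1-\theta}$. By \eqref{slave} and Lemma \ref{short}, and since $\beta>\theta$,
\begin{align*}
\int|u(t)-Q(z-h(t))|\,|\phi_r|&\lesssim r^{d+1}\big(Mr^{-3\beta/2}+M^2r^{-2\theta}\big)=o(Nr^{d+2}),\\
\int|u(1)-Q(z-h_0)|\,|\phi_r|&\lesssim\eps r^{d+1-\theta}=o(Nr^{d+2}).
\end{align*}
Since $\int\Delta\phi_r=0$, \eqref{CH} and \eqref{Mmu} give
\[
\Big|\int(u(t)-u(1))\phi_r\Big|\le C_\phi Mr^{d-1+\alpha}\int_0^t\sigma=C_\phi'Nr^{d+2}\,\tau^{(2-\theta-\alpha)/3},
\]
with $C_\phi'$ independent of $\tau$. Apply \eqref{shear} with $U=Q(z-h_0)$ and $\zeta=h(t)-h_0$, for which $Z=H(\tau)$. We get
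\[
2\Big|\int H(x,\tau)\phi(x,0)\,dx\Big|\le C_\phi'\,\tau^{(2-\theta-\alpha)/3},
\]
and the exponent is positive. So $H(\tau)\to0$ in distributions as $\tau\to0$. Proposition \ref{liouMS} now gives $H=0$ in all cases, a contradiction.
\end{proof}

\begin{lemma}[Diffusive scale]\label{bulk}
$M_\mu=o(M)$.
\end{lemma}

\begin{proof}
We now know that $\eps+M_h=o(M)$. Since $\mu_\Gamma=\gamma\kappa[h]+e$, Lemma \ref{unit}, \eqref{Mh} and \eqref{interp} give $\|\mu_\Gamma(t)\|=o(Mt^{-\beta/2})$. For $t/2\le t'\le t$ they also give
\begin{equation}\label{bdry}
|\mu_\Gamma(x,t)-\mu_\Gamma(x',t')|=o(M\sigma(t))\big(1+|x-x'|+|t-t'|^{1/3}\big)^\alpha .
\end{equation}

Suppose the lemma fails. Then one of the two inequalities in \eqref{Mmu} is reversed, with $cM$ in place of $M_\mu$, at some point $(X_*,t_*)$. For the first inequality put $r=\sqrt{t_*}$, and for the second put $r=|X_*-X'|+|t_*-t'|^{1/2}$. The bound on $\|\mu\|$ implies $r\lesssim\sqrt{t_*}$, and Lemma \ref{unit} implies $r\to\infty$. Again there are two cases.
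\begin{enumerate}
\item[(I)] If $r/\sqrt{t_*}\to0$, put $I=(-\infty,0]$, $t=t_*+r^2\tau$ and $\mu_*=\mu(X_*,t_*)$.
\item[(II)] If $r/\sqrt{t_*}$ has a positive limit, replace $r$ by $\sqrt{t_*}$. Put $I=(0,1]$, $t=r^2\tau$ and $\mu_*=0$.
\end{enumerate}
Let $N=M\sigma(t_*)r^\alpha$ and $m_k(X,\tau)=(\mu(X_*+rX,t)-\mu_*)/N$. By \eqref{Mmu}, $m_k$ converges locally uniformly to some $m$. In case (I), $m$ is nonconstant and $|m|\lesssim(|X|+|\tau|^{1/2})^\alpha$. In case (II), $m\not\equiv0$, $N=Mr^{-\beta}$ and $|m_k|\le\tau^{-\beta/2}$.

By \eqref{flat}, the interface moves by $o(r)$ in a time of order $r^2$. So the rescaled interface either converges to a fixed horizontal hyperplane $\Pi$, or leaves every compact set, in which case we put $\Pi=\emptyset$. By the bounds on $\mu_\Gamma$, the restriction of $m$ to $\Pi\times I$ is constant in case (I) and zero in case (II).

To find the equation off $\Pi$, consider $w=u(t)-u(t')$. Here $t'$ corresponds to a fixed $\tau'<\tau$ in case (I), and $t'=1$, $\tau'=r^{-2}$ in case (II). Then
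\[
-\Delta w+cw=\mu(t)-\mu(t'),\qquad c=u(t)^2+u(t)u(t')+u(t')^2-1,
\]
and $\|w\|\lesssim Nr^2$ by \eqref{dmu}. Let $X$ range over a compact set disjoint from $\Pi$. At the points $X_*+rX$ we have $c\to2$, and the distance from these points to $\{c<1\}$ is at least a fixed multiple of $r$. In case (II), Lemma \ref{short} also gives $\mu(1)^*\lesssim\eps r^{-\beta}=o(N)$ there.

Apply Lemma \ref{max}(i) with coefficient $\max\{c,1\}$. The additional source $(1-c)_+w$ contributes $O(Nr^2e^{-c'r})$ for some $c'>0$. Hence $w_k(X)=w(X_*+rX)/N$ is locally bounded off $\Pi$. It satisfies
\[
-r^{-2}\Delta w_k+cw_k=m_k(\tau)-m_k(\tau'),\qquad w_k=\Delta\int_{\tau'}^\tau m_k ,
\]
and we may pass to weak limits in both equations.

In case (I) we obtain $m_\tau=2\Delta m$ off $\Pi$. If $\Pi\ne\emptyset$, subtract the constant boundary value and reflect each half oddly. In any event we get an ancient solution of the heat equation with sublinear growth. So $m$ is constant, a contradiction.

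In case (II), $m_k(\tau')\to0$ off $\Pi$, and $\tau^{-\beta/2}$ is integrable. So $Z=\int_0^\tau m$ solves $Z_\tau=2\Delta Z$ off $\Pi$. It is bounded and continuous, and vanishes on $\Pi$ and at $\tau=0$. The maximum principle gives $Z=0$, hence $m=0$, again a contradiction.
\end{proof}

Proposition \ref{apriori} is now proved.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\eps$ be small. By Lemma \ref{short}, the solution is graphical on $[0,2]$ with $M<M_0$. Suppose it is graphical on $[0,T]$ with $M\le M_0$. Then $M\le C_0\eps<M_0/2$, and \eqref{slave} gives $\|u-Q(z-h)\|_{C^2}\le C\eps<c_1/2$.

All derivatives of $u$ are bounded independently of $T$. So the solution extends by a fixed time step, and by the implicit function theorem it remains graphical, with all derivatives of $h$ bounded. These bounds also show that $M$ is continuous in $T$. Hence the solution is global and graphical, with $M\le C_0\eps$ for every $T$.

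Estimates \eqref{main1} and \eqref{main2} follow from \eqref{Mh}--\eqref{interp} and \eqref{lay1}. For the last assertion take $\theta=1$ and $h_0=0$, decrease $\beta$ if necessary, and use Lemma \ref{short} for $t\le1$.
\end{proof}

\section{Asymptotic Behavior}

In this section $\theta=0$ and $\frac13<\beta<\frac12$, so that $\alpha>\frac12$. Every datum allowed in Theorem \ref{main} satisfies (H1)--(H2) for such a choice.

The two-phase Mullins--Sekerka flow of a graph $z=H(x,t)$ is
\begin{equation}\label{MS}
\partial_t\sgn(z-H)=\Delta m,\qquad m(x,H(x,t),t)=\gamma\kappa[H].
\end{equation}
The first equation is understood in distributions and the second for almost every $t>0$. We call $(H,m)$ a \emph{solution of size $K$ with datum $H_0$} if, in addition:
\begin{enumerate}
\item[(a)] $H_0$ has Lipschitz constant at most $K$;
\item[(b)] $H$ satisfies \eqref{Mh}, with $K,H_0$ in place of $M_h,h_0$, for all $0<t/2\le t'\le t$;
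\item[(c)] $[m(t)]_\alpha\le K\sigma(t)$ for almost every $t$.
\end{enumerate}
This class is invariant under spatial translations and under the scaling
\[
(H,m)\mapsto\big(\lambda^{-1}H(\lambda x,\lambda^3t),\ \lambda m(\lambda X,\lambda^3t)\big).
\]

\begin{theorem}\label{asym}
There are $\eps_1,K_0>0$ such that the following holds under (H1)--(H2) with $\eps\le\eps_1$. Problem \eqref{MS} has a unique solution of size $K_0$ with datum $h_0$, and the Cahn--Hilliard interface satisfies
\begin{equation}\label{conv}
t^{-1/3}\|(h-H)(t)\|+\|\nabla(h-H)(t)\|+t^{1/3}\|\nabla^2(h-H)(t)\|\longrightarrow0
\end{equation}
as $t\to\infty$, uniformly over all such data.
\end{theorem}

\begin{lemma}\label{unique}
If $K$ is small, two solutions of size $K$ with the same datum coincide.
\end{lemma}

\begin{proof}
Let $(H_i,m_i)$, $i=1,2$, be two such solutions. Each $m_i$ is harmonic off the graph of $H_i$ and sublinear, so it is determined by $H_i$. Put $D=H_1-H_2$. Let $E\le2K$ be the least constant for which $D$ satisfies \eqref{Mh}, with zero datum, for all $t>0$. By interpolation, $\|\nabla D\|\lesssim E$ and $\|\nabla^2D\|\lesssim Et^{-1/3}$.

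Set $\hat m_i(x,z,t)=m_i(x,z+H_i,t)$. Interior estimates give $|\nabla\hat m_i|\lesssim K\sigma|z|^{\alpha-1}$. Since $\alpha>\frac12$, this implies $\|\nabla\hat m_i\|_*\lesssim K\sigma$ in the Morrey norm
\[
\|F\|_*=\sup_{X,R}R^{1-\alpha}\Big(\frac1{|B_R|}\int_{B_R(X)}|F|^2\Big)^{1/2}.
\]
For compactly supported Lipschitz $\Phi$, the integral $\int\nabla m_i\cdot\nabla\Phi$ depends only on the trace of $\Phi$ on the graph. Testing \eqref{MS} with functions independent of $z$ near the graph, we therefore get
\[
\dv(\mathcal A_i\nabla\hat m_i)=-2\,\partial_tH_i\,\delta_0(z),\qquad
\mathcal A_i=\begin{pmatrix}\mathrm{Id}&-\nabla H_i\\-\nabla H_i^{T}&1+|\nabla H_i|^2\end{pmatrix}.
\]
Thus $q=\hat m_1-\hat m_2$ satisfies
\begin{equation}\label{diff}
\Delta q=-2D_t\,\delta_0(z)+\dv F,\qquad[q(\cdot,0,t)-\gamma\Delta D]_\alpha\lesssim KE\sigma,
\end{equation}
where $F=(\mathrm{Id}-\mathcal A_1)\nabla q+(\mathcal A_2-\mathcal A_1)\nabla\hat m_2$. The second estimate follows by expanding $\kappa[H_1]-\kappa[H_2]$ as for \eqref{curv}. Moreover $\|F\|_*\lesssim K\|\nabla q\|_*+KE\sigma$.

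In each half-space we use Campanato's estimate
\[
\|\nabla q\|_*\lesssim\|F\|_*+[q(\cdot,0,t)]_\alpha .
\]
To recall its proof, subtract the Poisson extension of the trace and reflect oddly. This gives $\Delta q'=\dv F'$ in the whole space, with $\|F'\|_*\lesssim\|F\|_*$. Harmonic replacement on balls gives $\|\nabla q'\|_*\le C\rho^{1-\alpha}\|\nabla q'\|_*+C_\rho\|F'\|_*$ for $0<\rho<1$. The left side is finite, so a small $\rho$ yields the estimate.

For small $K$ it follows that $[q]_\alpha\lesssim\|\nabla q\|_*\lesssim E\sigma$ and $\|F\|_*\lesssim KE\sigma$.

If the lemma is false, there is a sequence of such pairs with $K\to0$ and $E>0$. Carry out the selection and rescaling of Step 1 of Lemma \ref{interface}, with $D,0,E$ in place of $h,h_0,M$. That step needs no assumption on the size of $t_*$. It produces a limit $H\not\equiv0$ with the growth bound of case (I), or with $|H|\le\tau^{1/3}$ in case (II). The functions
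\[
\big(q(x_*+rx,rz,t)-q(x_*,0,t)\big)/N
\]
are equi-H\"older in space, locally in $\tau$, and have a weak-$*$ limit $m$. The rescaled field $rF/N$ tends to zero in $L^2_{\rm loc}$. So \eqref{diff} converges to \eqref{linMS}, which contradicts Proposition \ref{liouMS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{asym}]
Choose $K_0$ by Lemma \ref{unique}, and $\eps_1\le\eps_0$ with $C_0\eps_1\le K_0$. Take any sequence of Cahn--Hilliard solutions with $\eps\le\eps_1$, any points $x_*$, and any $\lambda\to\infty$. Translate $(x_*,h_0(x_*))$ to the origin, and put
\[
h^\lambda=\lambda^{-1}h(\lambda x,\lambda^3t),\qquad u^\lambda=u(\lambda X,\lambda^3t),\qquad\mu^\lambda=\lambda\mu(\lambda X,\lambda^3t).
\]
The bounds \eqref{Mh} and $[\mu]_\alpha\le M_\mu\sigma$ are invariant under this scaling. Along a subsequence, $\lambda^{-1}h_0(\lambda x)\to H_0$ locally uniformly, and $h^\lambda\to H$ locally uniformly in $t>0$, together with two $x$-derivatives.

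By \eqref{main2}, $u^\lambda\to\sgn(z-H)$ almost everywhere. By \eqref{dmu} and \eqref{slave}, $\mu^\lambda=\gamma\kappa[h^\lambda]+O(\lambda^{-\alpha}\sigma(t))$ on the graph of $h^\lambda$. Also $u^\lambda_t=\Delta\mu^\lambda$. As in Step 3 of Lemma \ref{interface}, we conclude that $H$ and a weak-$*$ limit of $\mu^\lambda$ form a solution of size $K_0$ with datum $H_0$. The same argument shows that solutions of \eqref{MS} of size $K_0$, with data vanishing at the origin, form a compact class.

Applying this to the data $Q(z-\lambda h_0(x/\lambda))$ proves existence with datum $h_0$. Lemma \ref{unique} gives uniqueness.

If \eqref{conv} fails, it fails along a sequence of data at points $(x_*,t_*)$ with $t_*\to\infty$. Rescale both $h$ and $H$ about $x_*$ with $\lambda=t_*^{1/3}$. The two limits are solutions of size $K_0$ with the same datum. At $(0,1)$ they differ in value or in a derivative of order at most two. This contradicts Lemma \ref{unique}.
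\end{proof}

\begin{corollary}\label{cone}
Suppose in addition that $\lambda^{-1}h_0(\lambda x)\to H_0(x)$ as $\lambda\to\infty$. Then the solution of \eqref{MS} with datum $H_0$ has the form $t^{1/3}\Phi(t^{-1/3}x)$, and
\[
t^{-1/3}h(t^{1/3}\,\cdot\,,t)\longrightarrow\Phi\quad\text{in }C^2_{\rm loc}(\R^d).
\]
If $H_0$ is not linear, then $\liminf_{t\to\infty}t^{1/3}\|\nabla^2h(t)\|>0$. The curvature bound in \eqref{main1} is therefore sharp for $\theta=0$.
\end{corollary}

\begin{proof}
The function $H_0$ is homogeneous of degree one, so by uniqueness its evolution is scale invariant. The preceding proof identifies every subsequential limit of $h^\lambda$ with this evolution, which gives the convergence. If $\nabla^2\Phi\equiv0$, then $\Phi$ is affine. Since $\Phi-H_0$ is bounded, $H_0$ is then linear.
\end{proof}

\begin{remark}
Theorem \ref{main} also yields a rigidity statement. Let $u$ be a bounded solution for $t\le0$ that satisfies (H1)--(H2), with $\theta=0$ and $\eps\le\eps_0$, at a sequence of times tending to $-\infty$. Starting \eqref{main1}--\eqref{main2} from those times gives $\mu=0$, $\nabla^2h=0$ and $u=Q((z-h)/\jb{\nabla h})$. Hence $u$ is a stationary planar front.
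\end{remark}

\end{document}
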